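\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\acl}{\operatorname{acl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Sh}{\mathrm{Sh}}

\begin{document}

\title{A Trichotomy for Separable Dp-minimal T-minimal Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a field existence theorem for dp-minimal t-minimal structures with the independent neighborhood property. We assume a uniform form of local injectivity, called \textit{separability}, which follows from definable finite choice. We show that if such a structure is not topologically 1-based, then a saturated elementary extension interprets an infinite field once a single infinitesimal neighborhood is named. An open subset of the original structure embeds in this field. In the definably locally compact case, nothing has to be named.

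Together with the group existence theorem of Castle and Hasson, this gives a trichotomy in the style of Peterzil and Starchenko, with no order, valuation, group or exchange property assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we construct fields from non-linear families of curves in tame topological structures. Castle and Hasson \cite{CH} proposed \textit{topological 1-basedness} as the notion of linearity for t-minimal structures with independent neighborhoods, and found abelian groups on the linear side. We treat the non-linear side for dp-minimal structures.

Our main result is the following (see Definitions \ref{D: separable} and \ref{D: compact} for the terminology).

\begin{introtheorem}\label{T: main}
Let $\M$ be a sufficiently saturated t-minimal structure with the independent neighborhood property, and let $\N\succ\M$ be sufficiently saturated with respect to $\M$. Assume that $\M$ is dp-minimal and separable, and is not topologically 1-based. Then there are $a_0\in M$, an $\M$-definable neighborhood $A$ of $a_0$, an infinite field $K$, and a map $\pi:A(N)\to K$, such that:
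\begin{enumerate}
\item $K$ and $\pi$ are interpretable in the expansion of $\N$ by the infinitesimal neighborhood $\mu(a_0)$, and hence in the Shelah expansion $\N^{\Sh}$.
\item $K$ has dp-rank $1$.
\item $\pi$ is injective on $A(M)$.
\end{enumerate}
If moreover $\M$ is definably locally compact, then $\M$ itself interprets an infinite field, into which a non-empty open subset of $M$ embeds definably.
\end{introtheorem}

Separability is automatic if there is a definable linear order, or if there are definable Skolem functions. In particular, Theorem \ref{T: main} applies to all dense weakly o-minimal theories, with or without exchange. The resulting trichotomy is Corollary \ref{C: trichotomy}.

\subsection{Background}

Peterzil and Starchenko \cite{PS} proved that near each point, an o-minimal structure is trivial, linear, or an expansion of a real closed field. Their field is built from the tangency of curves, which they define using the order. The last clause of Theorem \ref{T: main} reproves, with no use of the order beyond separability, that dense non-linear o-minimal structures interpret infinite fields.

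Much of o-minimal tame topology extends to dp-minimal and t-minimal structures \cite{SW, DG, Jvis}. Less is known about fields. Delon and Maalouf \cite{DM} construct groups in a class of non-trivial C-minimal structures. Castle, Hasson and Ye \cite{CHY} study the trichotomy for strongly minimal structures definable in tame topological ones. The closest result to ours is due to Walsberg \cite[Theorem B]{W}. He shows that a dp-minimal expansion of an \textit{archimedean ordered group} is linear, or else the Shelah expansion of some model interprets the real field. He also shows that a field can appear in the Shelah expansion of a trivial weakly o-minimal structure \cite[Theorem A]{W}, so the mere existence of such a field does not characterize non-linearity.

There is a reason to look for the field outside $M$. Even in a weakly o-minimal field, a definable function can be nowhere differentiable \cite{Jwom}, although generically it has a derivative in the Cauchy completion \cite{AHHJP}. Our field $K$ plays the role of this completion when no field is given in advance.

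\subsection{Separability and Interpolation}

Separability says that finite-to-one functions are injective on open sets, uniformly in families. It is an abstract form of characteristic zero: in algebraically closed valued fields of characteristic $p$, it fails for the maps $x\mapsto x^p-c^{p-1}x$. We do not settle the inseparable case.

The first step of the proof is the following theorem. A family of plane curves with two parameters $w=(a,b)$ is \textit{normal} if distinct members have finite intersection.

\begin{introtheorem}\label{T: intro interpolation}
Let $\M$ be dp-minimal, separable and t-minimal, with the independent neighborhood property. Let $G(x,w,z)$ be definable and normal in $w$ near a generic point $(x,w,z)$. Let $x_1\neq x_2$ lie in $\mu(x)$, and let $z'\in\mu(z)$. Then
$$w'\mapsto\bigl(G(x_1,w',z'),\,G(x_2,w',z')\bigr)$$
is injective on $\mu(w)$, and its image does not depend on $z'$.
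\end{introtheorem}

Over a field, this would say that the slope of an infinitesimal secant depends continuously on $z$. The statement itself needs no algebra, and it lets us define tangent vectors intrinsically.

\subsection{Summary of the Paper}

\begin{itemize}
\item Section 2 extracts a normal family from a failure of topological 1-basedness. This is a version, without exchange, of the reduction to plane curves in \cite[\S 5.5]{CH}.
\item Sections 3 and 4 study externally definable sets and prove Theorem \ref{T: intro interpolation}.
\item Section 5 defines tangent vectors, and shows that those of a given size generate an abelian topological group.
\item Sections 6 and 7 show that the derivatives of a normal family are locally closed under sums and products. The field $K$ consists of their fractions. Obtaining the two operations from sums and compositions of curves is an idea of \cite{PS}; compare also \cite{HZ}.
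\end{itemize}

\subsection{Notation and model theoretic generalities}

We follow the conventions of \cite{CH}. Thus $M$ carries a Hausdorff topology with a $\emptyset$-definable basis. \textit{T-minimality} means that a definable subset of $M$ is infinite exactly when it has interior. The \textit{independent neighborhood property} means that for each tuple $p$ and small set $P$, there are arbitrarily small neighborhoods of $p$ defined over parameters $t$ with $\dim(p/Pt)=\dim(p/P)$. We call these neighborhoods \textit{independent}. We use topological 1-basedness only through \cite[Theorem 2]{CH}: it holds if and only if, for all real tuples $c$ and $t$, any two fibers of $\mu(ct/\emptyset)\to\mu(t/\emptyset)$ are equal or disjoint.

A point is \textit{standard} if it lies in $\M$. Unless we say `$\N$-definable', definable sets have parameters in $\M$. A \textit{box} is a non-empty product of basic open sets of $\M$, and we identify it with its set of $\N$-points. For standard $p$, the intersection of all boxes containing $p$ is $\mu(p)$. We write $\mu(p/\emptyset)$ for the realizations of $\tp(p)$ in $\mu(p)$.

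An \textit{ict-pattern} of depth $n$ and width $k$ consists of $n$ formulas and $k$ instances of each, such that for every choice of one instance of each formula, some point satisfies exactly the chosen instances. Dp-minimality says that no two formulas in one variable have patterns of every width. By \cite{KOU}, the same then holds for $n+1$ formulas in $n$ variables.

\section{Generic Points and Normal Families}

\textbf{From now on, $\M$ is a sufficiently saturated t-minimal structure with the independent neighborhood property, and $\N\succ\M$ is sufficiently saturated with respect to $\M$.}

\subsection{Generic Points}

A tuple $p\in M^n$ is \textit{generic} over a small set $P$ if $\dim(p/P)=n$. A \textit{grid} of size $k$ is a product of $k$-element subsets of $M$. We use the following from \cite[\S 2]{Jvis} and \cite[\S 2]{CH}.

\begin{fact}\label{F: generic}
\begin{enumerate}
\item A definable subset of $M^n$ has interior if and only if it contains grids of every size.
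\item A tuple is generic over $P$ if and only if it is $\acl$-independent over $P$, if and only if its type over $P$ is open. Every non-empty open set contains such a tuple.
\end{enumerate}
\end{fact}

\begin{lemma}\label{L: local form}
Let $p$ be generic over $P$, and let $f$ be a $P$-definable function from a neighborhood of $p$ to $M$. Then $f$ is continuous near $p$. For each $i$, one of the following holds:
\begin{enumerate}
\item Near $p$, the function $f$ does not depend on the $i$-th variable.
\item Replacing the $i$-th coordinate by the value of $f$ is a homeomorphism from a neighborhood of $p$ onto a neighborhood of a tuple generic over $P$.
\end{enumerate}
\end{lemma}

In case (2) we call the $i$-th variable \textit{essential}. The inverse homeomorphism becomes definable when we name an independent neighborhood, and we do so without comment.

\begin{proof}
Continuity is in \cite[\S 3.4]{CH}. Let $p'$ be $p$ with $p_i$ replaced by $f(p)$. If $p_i\in\acl(Pp')$, then $p$ and $p'$ are interalgebraic over $P$. So $p'$ is generic, and $\mu(p)\to\mu(p')$ is a homeomorphism by \cite[\S 4.2]{CH}. Compactness gives (2). Otherwise $p_i$ is interior to its fiber, so $f$ is constant as the $i$-th variable ranges over a neighborhood of $p_i$. Taking this neighborhood independent gives (1).
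\end{proof}

\begin{lemma}\label{L: extension}
\begin{enumerate}
\item Let $p$ be generic over $P$. Let $V$ be a non-empty open set which is type-definable over $P$, or is a neighborhood of a subtuple of $p$. Then $(p,q)$ is generic over $P$ for some $q\in V$.
\item Let $M_0$ be a small model, and let $p_i$ be generic over $P_i\supset M_0$ for $i=1,2$. Every non-empty open $M_0$-definable set contains a $q$ such that $(p_i,q)$ is generic over $P_i$ for both $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The second case reduces to the first by shrinking $V$ to an independent neighborhood. In the first case, take a generic point of the open set $\tp(p/P)\times V$, and apply an automorphism over $P$.

(2) Choose the coordinates of $q$ one at a time, each realizing a non-algebraic type over all the data which is finitely satisfiable in $M_0$. Finite satisfiability preserves the $\acl$-independence of the earlier coordinates.
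\end{proof}

\begin{remark}\label{R: definable}
Consider a condition on standard $p$ of the form `for all $\xi\in\mu(p)^k$ there is $\eta\in\mu(p)^l$ with $\phi(p,\xi,\eta)$', where $\phi$ is over $P$. By saturation, it says that for every box $O\ni p$ there is a box $O'\ni p$ such that each $\xi\in (O')^k$ has a witness in $O^l$. So it is $P$-definable. The same holds if further variables, ranging over definable sets, are quantified universally along with $\xi$. Such a condition holds at a generic point as soon as it holds at standard points arbitrarily close to it.
\end{remark}

\subsection{Normal Families}

\begin{definition}
A \textit{normal family} is a continuous definable function $F(x,a,b)$ on a box, such that for $(a,b)\neq(a',b')$ the \textit{curves} $F(\cdot,a,b)$ and $F(\cdot,a',b')$ agree at only finitely many points. A function $G(x,w,z)$, with $w=(a,b)$ and $z$ a tuple, is \textit{normal in $w$} at a point if on some box around this point, $G$ is continuous and is a normal family for each fixed $z$.
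\end{definition}

At a generic point of a normal family, each of $x,a,b$ is essential, since otherwise distinct curves would coincide locally. So we may use $(x,y,a)$ as coordinates, where $y=F(x,a,b)$, and speak of the curve through $(x,y)$ with parameter $a$.

\begin{proposition}\label{P: normal}
If $\M$ is not topologically 1-based, then it has a normal family.
\end{proposition}

\begin{proof}
Assume there is no normal family. We first show that every $P$-definable function $f(\bar x,\bar t)$ has the following property at a generic point:
\begin{itemize}
\item[(L)] If $\bar t',\bar t''\in\mu(\bar t)$, and $f(\cdot,\bar t')$ and $f(\cdot,\bar t'')$ agree at one point of $\mu(\bar x)$, then they agree on all of $\mu(\bar x)$.
\end{itemize}

Begin with $f(x,a,b)$. If some variable is inessential, (L) is immediate. Otherwise use the coordinates $(x,y,a)$. For fixed $(x,y)$, call two parameters equivalent if their curves through $(x,y)$ have the same germ at $x$.

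Suppose $a$ is not interior to its class. Then this is so throughout a box around $(x,y,a)$, so the classes within this box are finite. Choose an independent neighborhood $V$ of $a$ containing no other point of its class. Then for all $(x',y',a')$ near $(x,y,a)$, the class of $a'$ meets $V$ only in $a'$. Two curves agreeing at infinitely many points agree on an open set, so $f$ is a normal family on a small box. This is a contradiction.

Thus $a$ is interior to its class. Choose $a^*$ in this class with $(x,y,a,a^*)$ generic. The two curves agree on a neighborhood $V$ of $x$, which we take independent. Then for all $(x',y',a')\in\mu(x,y,a)$, the curves through $(x',y')$ with parameters $a'$ and $a^*$ agree on $V$. This gives (L).

Now let $f$ be arbitrary. The case just treated applies to any one variable of $\bar x$ and any two of $\bar t$. By compactness it holds on a neighborhood, which we take independent, so it persists when the other variables are moved infinitesimally. We may therefore move the coordinates of $\bar x$ one at a time. We may also assume that $t_1$ is essential. For $j=2,3,\dots$ in turn, change $t'_j$ to $t''_j$, and adjust $t'_1$ so as to keep the value of $f$ at the given point. None of these steps changes the function of the chosen coordinate of $\bar x$. At the end $t'_1=t''_1$, by injectivity in $t_1$. This proves (L).

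Finally, let $c$ and $t$ be real tuples. By \cite[\S 4.2]{CH}, $\mu(ct/\emptyset)$ projects bijectively onto $\mu(z)$, where $z$ is a basis of $ct$. After naming an independent neighborhood, all coordinates of $ct$ are definable functions of $z$. If a coordinate of $t$ depends essentially on a variable not coming from $t$, exchange the two using Lemma \ref{L: local form}. After finitely many exchanges $z=(\bar x,\bar t)$, where $\bar x\subset c$, $\bar t\subset t$, and $t$ is a function of $\bar t$ alone. Applying (L) to each coordinate of $c$ shows that any two fibers of $\mu(ct/\emptyset)\to\mu(t/\emptyset)$ are equal or disjoint. So $\M$ is topologically 1-based.
\end{proof}

\section{External Sets}

\begin{assumption}
\textbf{From now on, $\M$ is dp-minimal.}
\end{assumption}

\subsection{Subsets of the Standard Model}

A subset of a model is \textit{externally definable} if it is the trace of a definable set in an elementary extension.

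\begin{fact}\label{F: external}
In a model of an NIP theory:
\begin{enumerate}
\item (\cite{Sh}) The externally definable sets are closed under projections.
\item (\cite{CS}) For each externally definable $Z$, there is a definable family of sets such that every finite subset of $Z$ is contained in a member which is contained in $Z$.
\end{enumerate}
\end{fact}

By (1), a condition on standard points is externally definable in $\M$ if it is built from $\N$-formulas by quantifying over standard points and boxes.

\begin{lemma}\label{L: standard}
\begin{enumerate}
\item Let $Z\subset M^n$ be externally definable. If $Z$ contains grids of every size, then it has interior. Every box contains a box whose standard points all lie in $Z$ or all lie outside $Z$.
\item Let $Z(p,Q)$ be an externally definable relation between standard points $p$ and boxes $Q\ni p$, preserved by shrinking $Q$. Suppose every standard $p$ in a box $O$ satisfies $Z(p,Q)$ for some $Q$. Then there is a box $Q\subset O$ such that $Z(p,Q)$ holds for all standard $p\in Q$.
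\end{enumerate}
\end{lemma}

\begin{proof}
(1) This argument is as in \cite[\S 3.2]{Jdpf}. By compactness, Fact \ref{F: generic}(1) is uniform in definable families. So Fact \ref{F: external}(2) gives the first statement. The second follows by Ramsey's theorem for grids.

(2) Apply Fact \ref{F: external}(2) to $Z$, and to finitely many pairs $(p,Q)\in Z$ whose first entries form a large grid in $O$. We obtain a definable $Z'\subset Z$ whose projection has interior in $O$. Take $(p,Q')\in Z'$ with $p\in O$ generic over the parameters of $Z'$, and take an independent neighborhood $V\subset Q'$ of $p$. Then every standard $p'$ near $p$ satisfies $Z'(p',Q'')$ for some $Q''\supset V$. Any small enough box around $p$ works.
\end{proof}

In particular, the externally definable subsets of $M^n$ with empty interior are closed under finite unions.

\subsection{Subsets of the Extension}

We call a subset of $N^n$ \textit{external} if it is externally definable in $\N$. The structure $\N^{\Sh}$ names all such sets, and is dp-minimal by Fact \ref{F: external}(1). Each $\mu(p)$ is external: by compactness, it is the trace of a basic open set in a larger model.

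The next lemma is reminiscent of compact domination \cite{HPP}. We will mostly use it in this form: an external condition which holds at all standard points of a box holds at \textit{all} points of a smaller box.

\begin{lemma}\label{L: domination}
Let $Z\subset N^n$ be external. Every box contains a box which is contained in $Z$ or disjoint from $Z$.
\end{lemma}

\begin{proof}
Write $Z=\phi(N,c)$, with $c$ in an elementary extension. By Lemma \ref{L: standard}, after shrinking the box $O$ and possibly negating $\phi$, no standard point of $O$ lies in $Z$. Suppose that $Z$ nevertheless meets every box in $O$.

Fix $k$, and choose $k$ disjoint basic open sets in each factor of $O$. Their products are boxes $O_\eta$, for $\eta\in k^n$. We construct standard $c_1,\dots,c_k$ and standard $p_{\eta,j}\in O_\eta$ such that $\phi(p_{\eta,j},c_l)$ holds exactly when $j=l$. This is an ict-pattern of depth $n+1$ and width $k$ in $n$ variables, a contradiction.

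Suppose $j$ steps have been completed, and we have boxes $O'_\eta\subset O_\eta$ disjoint from $\phi(x,c_l)$ for all $l\leq j$. The set $\phi(x,c)$ meets each $O'_\eta$ and omits the points chosen so far. Its complement has interior in each $O'_\eta$, by Fact \ref{F: generic}(1). These are finitely many first-order properties of $c$ over $M$, so some standard $c_{j+1}$ has them. Choose standard $p_{\eta,j+1}\in O'_\eta$ satisfying $\phi(x,c_{j+1})$, and shrink each $O'_\eta$ to avoid $\phi(x,c_{j+1})$.
\end{proof}

Say that a set $D$ \textit{splits} a set $X$ if $X$ meets both $D$ and its complement.

\begin{corollary}\label{C: split}
An $\N$-definable subset of $N$ splits $\mu(c)$ for only finitely many $c\in M$.
\end{corollary}

\begin{proof}
The set of such $c$ is externally definable, and has empty interior by Lemma \ref{L: domination}. Apply Lemma \ref{L: standard}(1).
\end{proof}

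\subsection{Finitely Many Germs}

The following is known in several settings \cite{Si, Jdp, SW}. We include the argument.

\begin{lemma}\label{L: germs}
Let $e\in M$, and let $\phi(x,y)$ be a formula over $M$ with $x$ a single variable. Only finitely many $\phi$-types over $M$ are realized in $\mu(e)$.
\end{lemma}

\begin{proof}
Otherwise we can inductively choose $\epsilon_j\in\mu(e)-\{e\}$ and standard instances $X_j$ of $\phi$ or $\neg\phi$, with $\epsilon_j\notin X_j$ and $\epsilon_i\in X_j$ for $i>j$. By Ramsey's theorem, we may assume that $\epsilon_i\in X_j$ for all $i<j$, or for no $i<j$. Let $Y_j$ be the complement of $X_j$ in the first case, and $X_{j-1}-X_j$ in the second. Then $\epsilon_i\in Y_j$ exactly when $i=j$.

Fix $k$. For each $j\leq k$, there are standard points other than $e$, arbitrarily close to $e$, lying in $Y_j$ and in no other of $Y_1,\dots,Y_k$. Choose boxes $B_1\supset\dots\supset B_{k+1}$ around $e$ so that each $B_i-B_{i+1}$ contains such a point for every $j$. The sets $B_i-B_{i+1}$ and $Y_j$ form an ict-pattern of depth 2 and width $k$, a contradiction.
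\end{proof}

\subsection{Separability}

\begin{definition}\label{D: separable}
$\M$ is \textit{separable} if for every definable family $(f_c)$ of finite-to-one functions from a non-empty open set $A\subset M$ to $M$, there are finitely many non-empty open $A_1,\dots,A_k\subset A$ such that each $f_c$ is injective on some $A_i$.
\end{definition}

Recall from \cite{DG} that \textit{definable finite choice} means that definable surjections with finite fibers have definable sections.

\begin{lemma}
If $\M$ has definable finite choice, then it is separable.
\end{lemma}

\begin{proof}
For $c$ in $\N$, finite choice partitions $A$ into finitely many $\N$-definable sets on which $f_c$ is injective. By Lemma \ref{L: domination}, one of them contains a box. By saturation of $\N$, finitely many boxes suffice for all $c$.
\end{proof}

The converse fails. For example, algebraically closed valued fields of equicharacteristic zero are separable, by the Jacobian property \cite{CHR}.

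\begin{assumption}
\textbf{From now on, $\M$ is separable.}
\end{assumption}

\begin{lemma}\label{L: injective}
Every $\N$-definable function from a box $A\subset N$ to $N$ is either injective or locally constant on some smaller box.
\end{lemma}

\begin{proof}
By Lemma \ref{L: domination}, we may assume the function is locally constant at every point of $A$, or at none. In the latter case its fibers have no interior, so they are finite. Apply separability.
\end{proof}

\section{The Interpolation Theorem}

\subsection{Absorption}

Let $\Phi(a,c,z)$ be an $\N$-definable function from a box to $N$, where $a$ and $c$ are single variables.

\begin{definition}
We say that \textit{$a$ absorbs $c$} at a standard point $p=(a,c,z)$ if for all $(a',c',z')\in\mu(p)$ and $c''\in\mu(c)$, there is $a''\in\mu(a)$ with $\Phi(a'',c'',z')=\Phi(a',c',z')$.
\end{definition}

By saturation this is an externally definable condition on $p$. In a field, with $\delta$ infinitesimal, $a$ absorbs $c$ in $a+\delta c$ but not in $\delta a+c$. In the second example, a standard change in $a$ can be undone by an infinitesimal change in $c$. Dp-minimality shows that absorption can only fail in this way.

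\begin{lemma}\label{L: absorb}
Suppose $a$ absorbs $c$ at no standard point of the box $O=A\times C\times Z$. Then there is a box in $A\times A\times C\times Z$ whose standard points $(a,a',c,z)$ all satisfy
\begin{equation}\label{E: negligible}
\Phi(a,c,z)\in\Phi(a',\mu(c),z).
\end{equation}
\end{lemma}

\begin{proof}
For boxes $A'\subset A$ and $Q\subset O$, let $Q_C$ be the middle factor of $Q$, and consider the condition
\begin{equation}\label{E: uniform}
\Phi(a',c',z')\in\Phi(A',c'',z')\quad\text{for all }(a',c',z')\in Q\text{ and }c''\in Q_C.
\end{equation}
By saturation, each standard $p=(a,c,z)\in O$ has a box $A'\ni a$ such that (\ref{E: uniform}) fails for every $Q\ni p$. By Lemma \ref{L: standard}(2), after shrinking $O$ we may take $A'=A$ for all $p$. Fix this $A$ and $C$, and put
$$D(q,z)=\{c\in C:q\in\Phi(A,c,z)\}.$$

The set of standard $p=(a,c,z)$ with $\mu(c)\subset D(\Phi(p),z)$ has empty interior. Otherwise, Lemma \ref{L: standard}(2) gives a box $Q$ with $Q_C\subset D(\Phi(p),z)$ for all standard $p\in Q$. By Lemma \ref{L: domination} this holds for all $p$ in a smaller box, which gives (\ref{E: uniform}). So there is a box $O'=A'\times C'\times Z'\subset O$ such that $D(\Phi(p),z)$ splits $\mu(c)$ for all standard $p\in O'$.

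Suppose the lemma fails. Then the standard solutions of (\ref{E: negligible}) form an externally definable set with empty interior. Fix $k$. By Lemma \ref{L: standard}(1), there are standard $a_1,\dots,a_k\in A'$ and $z\in Z'$, and a non-empty open set of standard $c\in C'$, such that $\Phi(a_i,c,z)\notin\Phi(a_l,\mu(c),z)$ whenever $i\neq l$. By saturation and Lemma \ref{L: standard}(2), there is a box $C''\subset C'$ such that
$$\Phi(a_i,c,z)\notin\Phi(a_l,C'',z)\quad\text{for all standard }c\in C''\text{ and all }i\neq l.$$

By Corollary \ref{C: split}, for each $i$ the set of standard $(c,c')$ such that $D(\Phi(a_i,c,z),z)$ splits $\mu(c')$ has empty interior. So we can choose standard $c_1,\dots,c_k\in C''$ such that, writing $q_{ij}=\Phi(a_i,c_j,z)$, the set $D(q_{ij},z)$ splits $\mu(c_l)$ exactly when $l=j$. For small enough boxes $C_l\ni c_l$, we then have
$$q_{ij}\in\Phi(a_l,C'',z)\iff l=i,\qquad D(q_{ij},z)\text{ splits }C_l\iff l=j.$$
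This is an ict-pattern of depth 2 and width $k$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T: intro interpolation}}

The idea is that a failure of interpolation makes one curve tangent, at every point, to the members of a one-parameter family. A small perturbation of that family then meets the curve twice in every infinitesimal neighborhood, against separability.

\begin{proof}
Let $(x_0,a_0,b_0,z_0)$ be the given generic point. By Remark \ref{R: definable}, it suffices to prove the conclusion at some standard point of each small box around it. Use the coordinates $q=(x,y,a,z)$, and write $b=H(x,y,a,z)$.

Define $\sigma$ by $G(\sigma(x,\epsilon),a_0,b_0,z_0)=G(x,a_0,\epsilon,z_0)$. For standard $x$ near $x_0$ and $x'\in\mu(x)$, the map $\sigma(x',\cdot)$ is a bijection $\mu(b_0)\to\mu(x)$ sending $b_0$ to $x'$. For $\epsilon\in\mu(b_0)-\{b_0\}$, put
$$\Phi_\epsilon(x,y,a,z)=G\bigl(\sigma(x,\epsilon),a,H(x,y,a,z),z\bigr).$$
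The conclusion holds at a standard $q$ provided that, for every such $\epsilon$:
\begin{enumerate}
\item[(i)] $\Phi_\epsilon$ is injective in $a$ on $\mu(q)$, and
\item[(ii)] $a$ absorbs each coordinate of $z$ in $\Phi_\epsilon$ at $q$.
\end{enumerate}
By saturation, the set of $q$ satisfying one of these conditions depends only on the $\phi$-type of $\epsilon$ over $M$, for a suitable $\phi$. By Lemma \ref{L: germs}, we thus have finitely many externally definable conditions on $q$. By Lemma \ref{L: standard}(1), it is enough to fix $\epsilon$ and show that each condition holds at some standard point of each box.

\textit{Condition (i).} Fix standard $x,y,z$. Suppose $\Phi_\epsilon(x,y,\cdot,z)$ is locally constant at a standard $a$. Since $\epsilon\notin M$, the same holds with infinitely many standard elements in place of $\epsilon$. So there are curves with parameters $a'\neq a$ meeting the curve with parameter $a$ in arbitrarily many points. This contradicts normality.

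By Lemma \ref{L: injective}, the standard $q$ such that $\Phi_\epsilon(x,y,\cdot,z)$ is injective on a box around $a$ are therefore dense. Lemmas \ref{L: standard} and \ref{L: domination} now give a box on which $\Phi_\epsilon$ is injective in $a$.

\textit{Condition (ii).} Let $c$ be a coordinate of $z$, and suppose $a$ absorbs $c$ at no standard point of some box. We suppress the other coordinates of $z$. For fixed $(x,y,a)$, call two values of $c$ equivalent if their curves through $(x,y)$ have the same germ at $x$.

Only finitely many $c$ lie in the closure of a class other than their own. Indeed, if an open set $V$ consisted of such points, some class would have an interior point in $V$, and no other class can accumulate there. After shrinking the box, we may thus assume that none of its standard points is of this kind.

Apply Lemma \ref{L: absorb}, and choose a standard point $(x,y,a,a',c)$ of the resulting box with $a\neq a'$. Let $\gamma$ be the curve through $(x,y)$ with parameters $(a,c)$, and put
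$$R(x',c')=H(x',\gamma(x'),a',c').$$
For each standard $x'$ near $x$, (\ref{E: negligible}) at the point $(x',\gamma(x'))$ gives $c'\in\mu(c)$ with $R(x',c')=R(\sigma(x',\epsilon),c')$. So every box around $x'$ contains another point of the fiber of $R(\cdot,c')$ through $x'$.

This last property depends only on the $\psi$-type of $c'$ over $M$, for a suitable $\psi$. By Lemmas \ref{L: germs} and \ref{L: standard}(1), a single $c^*\in\mu(c)$ has it for all standard $x'$ in some box. So $R(\cdot,c^*)$ is injective on no smaller box. By Lemma \ref{L: injective}, it is locally constant at some standard $x'$.

This means that the curve through $(x',\gamma(x'))$ with parameters $(a',c^*)$ has the same germ at $x'$ as $\gamma$. The values of $c^*$ with this property form a definable equivalence class, whose closure contains $c$. By our choice of box, $c$ belongs to the class. So distinct curves, with parameters $(a,c)$ and $(a',c)$, share a germ. This contradicts normality.
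\end{proof}

By compactness, it follows that on some box around a generic point, distinct curves with the same $z$ meet at most once.

\section{Tangent Vectors}

\textbf{From now on, $\M$ is not topologically 1-based. We fix a normal family $F$, defined over a small model $M_0\prec M$. `Generic' means generic over $M_0$.}

By Lemma \ref{L: local form} and elementarity, the domain of $F$ contains a point $(o,o',o'')\in M_0^3$ near which we can solve continuously for $x$ and for $b$. Compose $F$ with the inverse of $F(\cdot,o',o'')$, and reparametrize $b$. We may then assume that $o''=o$, and that
$$W(y,t):=F(y,o',t)\quad\text{satisfies}\quad W(y,o)=y,\quad W(o,t)=t.$$
Let $\Omega$ and $\Omega'$ be the intersections of all $M_0$-definable neighborhoods of $o$ and $o'$, respectively. These sets are open, and $W$ makes $\Omega$ a loop (a quasigroup with identity). All base points below lie in $\Omega$. For $x,y\in\Omega$ and $a\in\Omega'$, let $F_a^{x,y}$ be the curve through $(x,y)$ with parameter $a$.

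\subsection{Equivalence of Vectors}

A \textit{vector} at a generic point $x\in\Omega$ is an ordered pair of distinct points of $\mu(x)$. Functions act on vectors coordinatewise. If $G$ is $M_0$-definable and normal in $w$ at a generic point $(x,w,z)$, put
$$G_\mu(v)=\{G(v,w',z):w'\in\mu(w)\}.$$

\begin{lemma}\label{L: canonical}
Let $G$ and $G'$ be two such families, at $(x,w,z)$ and $(x,w',z')$. If $G_\mu(v)$ meets $G_\mu(v')$, then $G'_\mu(v)=G'_\mu(v')$.
\end{lemma}

\begin{proof}
First suppose $(x,w,z,w',z')$ is generic, and let $y=G(x,w,z)$. The family $G'(\cdot,w',z')\circ G(\cdot,w,z)^{-1}$ is normal in $w'$ at the generic point $(y,w,z,w',z')$. Suppose $G(v,w_1,z)=G(v',w_2,z)=u$, with $w_1,w_2\in\mu(w)$. Apply Theorem \ref{T: intro interpolation} to this family and the pair $u$. The image for $w_1$ is $G'_\mu(v)$, and the image for $w_2$ is $G'_\mu(v')$. So they are equal.

In general, Lemma \ref{L: extension}(2) gives a parameter for $F$ which is generic together with each of the two tuples. Apply the first case to $G$ and $F$, and then to $F$ and $G'$.
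\end{proof}

\begin{definition}
Two vectors at $x$ are \textit{equivalent}, written $v\sim v'$, if $G_\mu(v)=G_\mu(v')$ for some (equivalently, every) $G$ as above.
\end{definition}

For the family of lines over a field, $(x_1,x_2)\sim(x'_1,x'_2)$ means that the ratio of $x_2-x_1$ to $x'_2-x'_1$ lies in $\mu(1)$. In general, $\sim$ is external, and is preserved by reversing both vectors.

\begin{lemma}\label{L: functor}
\begin{enumerate}
\item Let $g$ be $M_0$-definable near a generic point $(x,z)$, with $x$ essential and $x,g(x,z)\in\Omega$. For vectors $v,v'$ at $x$ and $z',z''\in\mu(z)$, we have $v\sim v'$ if and only if $g(v,z')\sim g(v',z'')$.
\item Let $G$ be as above, with $G(x,w,z)\in\Omega$. For each vector $v$ at $x$ and each $z'\in\mu(z)$, the map $w'\mapsto G(v,w',z')$ is a bijection from $\mu(w)$ onto the class of $G(v,w,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a parameter $w$ for $F$ with $(x,z,w)$ generic, and put $G(x,w,z)=F(g(x,z),w)$. By Theorem \ref{T: intro interpolation}, $F_\mu(g(v,z'))=G_\mu(v)$ and $F_\mu(g(v',z''))=G_\mu(v')$.

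(2) By Theorem \ref{T: intro interpolation}, the map is a bijection onto $G_\mu(v)$. By (1), this set is contained in the class of $G(v,w,z)$. Conversely, by (1) any vector in this class is $G(v',w,z)$ for some $v'\sim v$, and so lies in $G_\mu(v')=G_\mu(v)$.
\end{proof}

For $r\in\mu(x)$ and a vector $v$ at $x$, put
$$r+[v]=\{r':(r,r')\sim v\},\qquad r\equiv_vr'\iff r+[v]=r'+[v].$$
We identify each $u\in\mu(x)-\{x\}$ with the vector $(x,u)$, and write $[u]$ for $x+[u]$.

\begin{definition}
A \textit{tangent isomorphism} is a bijection $g:\mu(x)\to\mu(y)$ which is the restriction of an $\N$-definable injection, sends $x$ to $y$, and satisfies $v\sim v'\iff g(v)\sim g(v')$.
\end{definition}

Such a map satisfies $g(r+[v])=g(r)+[g(v)]$, so it carries $\equiv_v$ to $\equiv_{g(v)}$.

\subsection{Adding Vectors}

Let $(y,t)\in\Omega^2$ be generic, and let $e=W(y,t)$. Every generic $e\in\Omega$ arises in this way. The maps $\alpha=W(\cdot,t)$ and $\beta=W(y,\cdot)$ are tangent isomorphisms onto $\mu(e)$. The operation
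$$u*u'=W(\alpha^{-1}u,\beta^{-1}u')$$
makes $\mu(e)$ a loop with identity $e$.

We recall two facts about loops \cite{Br}. The \textit{multiplication group} is generated by the left and right translations. An equivalence relation invariant under it is the coset relation of a normal subloop. The points fixed by all \textit{inner mappings}, that is, by the stabilizer of the identity, form the \textit{center}. This is an abelian group, whose elements commute and associate with all elements of the loop.

By Lemma \ref{L: functor}(1), every element of the multiplication group of $\mu(e)$ sends each vector to an equivalent one. So for $u\neq e$,
$$r+[u]=r*[u]=[u]*r,$$
and $\equiv_u$ is the coset relation of a normal subloop $\nu(u)$. The set $[u]$ is a union of cosets of $\nu(u)$, and is preserved by inner mappings.

\begin{lemma}\label{L: sum}
Let $(x,w_1,w_2,z)$ be generic. For $i=1,2$, let $G_i(x,w_i,z)$ be $M_0$-definable and normal in $w_i$ at this point, with values $y$ and $t$ respectively. For $x_1\in\mu(x)-\{x\}$, put $u_1=\alpha G_1(x_1,w_1,z)$ and $u_2=\beta G_2(x_1,w_2,z)$. Then $u_1*u_2\neq e$, and
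$$\nu(u_1)=\nu(u_2)=\nu(u_1*u_2).$$
Moreover $[u_1]$ is a single coset of this subloop.
\end{lemma}

\begin{proof}
The family $W(G_1,G_2)$ is normal in $w_1$ and also in $w_2$. In particular $x$ is essential in it, so $u_1*u_2\neq e$. Apply Lemma \ref{L: functor}(2) to this family and to $G_1$ and $G_2$, considering only those parameters which keep the values $y$ and $t$ at $x$. We obtain
$$[u_1]*u'_2=[u_1*u_2]=u'_1*[u_2]\quad\text{for all }u'_1\in[u_1],\ u'_2\in[u_2].$$
The second equality says that $[u_1]$ lies in one class of $\equiv_{u_2}$. So
$$\nu(u_1)*u_1\subset[u_1]\subset\nu(u_2)*u_1.$$
The first equality gives the same with the indices reversed. Thus $\nu(u_1)=\nu(u_2)$, and $[u_1]$ and $[u_2]$ are cosets of this subloop. Then so is $[u_1*u_2]=u_1*[u_2]$, which implies that $\nu(u_1*u_2)=\nu(u_2)$.
\end{proof}

\begin{corollary}\label{C: central}
\begin{enumerate}
\item For each $u\in\mu(e)-\{e\}$, the set $[u]$ is a coset of $\nu(u)$. It is a non-identity element of the center of $\mu(e)/\nu(u)$.
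\item Let $(x,y,a)$ be generic, and let $v$ be a vector at $x$. The relation $\equiv$ associated to $F_{a_1}^{x,y}(v)$ is the same for all standard $a_1$ near $a$.
\end{enumerate}
\end{corollary}

\begin{proof}
Extend the given tuple to a generic $(x,y,t,a,a')$, and apply Lemma \ref{L: sum} with $G_1=G_2=F$. As $x_1$ varies, $u_1$ takes all values in $\mu(e)-\{e\}$. So each $[u]$ is a coset. It is fixed by inner mappings and does not contain $e$, which gives (1). For (2), replacing $a$ by a nearby $a_1$ keeps the tuple generic and does not change $u_2$. So it does not change $\nu(u_1)$, and we transfer this by $\alpha^{-1}$.
\end{proof}

\subsection{Tangent Groups}

\begin{definition}
Let $u\in\mu(e)-\{e\}$. The \textit{tangent group} $T(u)$ is the subgroup of the center of $\mu(e)/\nu(u)$ generated by the cosets $[u']$ with $\nu(u')=\nu(u)$. We call these cosets the \textit{generators}, and write $T(u)$ additively.
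\end{definition}

By Lemma \ref{L: functor}(2), $[u]$ is the image of some $\mu(a)$ under an $\N$-definable map. So all cosets of $\nu(u)$ are type-definable in $\N$. We topologize $T(u)$ as follows. For each $\N$-definable set $D$ containing a coset, the elements of $T(u)$ meeting $D$ form a basic neighborhood of that coset. By saturation of $\N$, this is a Hausdorff group topology.

\begin{lemma}\label{L: derivative}
A tangent isomorphism $g$ induces an isomorphism of topological groups $T(u)\to T(g(u))$.
\end{lemma}

\begin{proof}
The map $g$ induces a bijection on cosets, and matches the generators. For a generator $[u']$ and any $r$, we have $g(r*[u'])=g(r)*[g(u')]$. So the induced map is additive on $T(u)$. It is a homeomorphism because $g$ and $g^{-1}$ are restrictions of $\N$-definable maps.
\end{proof}

Applied to the identity, this shows that $T(u)$ does not depend on the choice of $(y,t)$. The next lemma will prevent our ring from having zero multiplication. The idea is to add two curves whose slopes nearly cancel.

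\begin{lemma}\label{L: small}
Every neighborhood of $0$ in $T(u)$ contains a generator.
\end{lemma}

\begin{proof}
Choose $x$ and $a$ with $(x,y,e,a)$ generic, and write $u=\alpha F_a^{x,y}(x_1)$. Define $\iota_z$ by $W(y',\iota_z(y'))=z$. For $(a',z)$ near $(a,e)$, put $y_z=\iota_z^{-1}(t)$ and
$$u_2(a',z)=\beta\,\iota_z F_{a'}^{x,y_z}(x_1),\qquad m(a',z)=u*u_2(a',z).$$
Then $y_e=y$, so $m(a,e)=e$.

Let $(a',z)\in\mu(a,e)$. Lemma \ref{L: functor}(1), applied in turn to $F$, $\iota$ and $W$, gives $u_2(a',z)\sim u_2(a,e)$. Translating by $u$ gives $(u,m(a',z))\sim(u,e)$. Reversing these vectors, $u$ lies in both $m(a',z)*[u]$ and $[u]$. These are cosets of $\nu(u)$, so $m(a',z)\in\nu(u)$.

Now let $D\supset\nu(u)$ be $\N$-definable. By compactness, $m(a',z)\in D$ on a box around $(a,e)$. By Lemma \ref{L: extension}(1), choose standard $(a',z)$ in this box with $(x,y,e,a,a',z)$ generic. Lemma \ref{L: sum} applies with $G_1=F$ and $G_2=\iota_z\circ F$. It shows that $[m(a',z)]$ is a generator.
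\end{proof}

\section{Rigidity of Slopes}

We next show that sums and composites of curves which are tangent on one vector are tangent on many. We need this for non-standard parameters as well, since the sum of two standard slopes need not be standard.

\subsection{Good Boxes}

Let $G$ be $M_0$-definable and normal in $(a,b)$ at a generic point $(x,a,b,z)$, with $x$ and the value $y$ in $\Omega$. Let $G_{a'}$ be the curve through $(x,y)$ with parameters $(a',z)$.

\begin{definition}
A definable set $A$ is \textit{good} at $(x,y,z)$ if the following hold for all $a',a''\in A(N)$:
\begin{enumerate}
\item[(G1)] $G_{a'}$ restricts to a tangent isomorphism $\mu(x)\to\mu(y)$. Every curve with parameters $(a',z)$ through a point of $\mu(x,y)$ sends each vector $v$ at $x$ to a vector equivalent to $G_{a'}(v)$.
\item[(G2)] If $G_{a'}(v)\sim G_{a''}(v)$ for one vector $v$ at $x$, then this holds for all $v$.
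\end{enumerate}
\end{definition}

\begin{lemma}\label{L: good}
Some box around $a$ is good at all standard points near $(x,y,z)$.
\end{lemma}

\begin{proof}
Keeping the tuple generic, name a neighborhood on which distinct curves with the same $z$ meet at most once. Also name a parameter of $F$ with which to compute $\sim$ at $x$ and at $y$. Let $A_0\ni a$ be a small box whose points have the same type as $a$ over $x,y,z$ and these parameters.

Let $a'\in A_0$ be standard. Then (G1) holds by Lemma \ref{L: functor}(1). If $a''\in A_0$ and $G_{a'}(v)\sim G_{a''}(v)$, then $a''\in\mu(a')$, by Lemma \ref{L: functor}(2) and because curves meet at most once. So (G2) holds for all $a''\in A_0$. These are external conditions on $a'$, so Lemma \ref{L: domination} gives a good box in $A_0$.

By Remark \ref{R: definable}, goodness is a definable condition on $(x,y,z)$ and the parameters of the set. So $a$ has a good neighborhood too. Shrink it to an independent one. It is then good at all standard points near $(x,y,z)$.
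\end{proof}

\subsection{Test Vectors}

Choose a generic $(x_*,x,s)\in\Omega^2\times\Omega'$, and fix $\epsilon\in\mu(x_*)-\{x_*\}$. Put
$$\xi(x,s)=F_s^{x_*,x}(\epsilon).$$
By Lemma \ref{L: good}, there is a box $X\times S\subset\Omega\times\Omega'$ such that $(x_*,x,s)$ is generic, and $S$ is good at $(x_*,x)$, for all standard $(x,s)\in X\times S$. For standard $x\in X$ and any $s\in S$, the pair $v_s=(x,\xi(x,s))$ is then a vector at $x$. By (G1),
\begin{equation}\label{E: test}
(x',\xi(x',s))\sim v_s\quad\text{for all }x'\in\mu(x).
\end{equation}

\subsection{Sums and Composites}

Consider the two families
$$\Sigma(x,w,w')=W(F(x,w),F(x,w')),\qquad \Pi(x,w,w')=F(F(x,w),w'),$$
where $w=(a,b)$ and $w'=(a',b')$. Each is normal in $w$. We use the coordinates $(x,y,t,a,a')$, where $y=F(x,w)$, and $t$ is $F(x,w')$ for $\Sigma$ and $F(y,w')$ for $\Pi$. When $(x,y,t)$ is fixed, we write $\Sigma_{a,a'}$ and $\Pi_{a,a'}$ for the corresponding curves.

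\begin{definition}
Let $G$ be $\Sigma$ or $\Pi$, and fix standard $(x,y,t)$. We say that $G$ is \textit{rigid} on a box $A\times A'\times S'$ if, for all $(a_1,a'_1)$ and $(a_2,a'_2)$ in $A\times A'$, the relation $G_{a_1,a'_1}(v_s)\sim G_{a_2,a'_2}(v_s)$ holds for all $s\in S'$ or for none.
\end{definition}

\begin{proposition}\label{P: rigid}
Let $G$ be $\Sigma$ or $\Pi$. Every box $O\subset X\times\Omega^2\times(\Omega')^2\times S$ contains a box $O'$ with the following property. If $(x,y,t)$ is standard, and $Q$ is a box with $\{(x,y,t)\}\times Q\subset O'$, then $G$ is rigid on some box in $Q$.
\end{proposition}

\begin{proof}
Write $z=w'$, and return to the coordinates $p=(x,a,b,z)$. Let $\gamma$ denote the curve $G(\cdot,a,b,z)$. Start with a generic $p$ coming from $O$, and let $A^*\ni a$ be a small box as in Lemma \ref{L: good}. Now let $(p,z')$ vary in a small box around the initial value of $(p,z)$, and let $s$ vary in the last factor of $O$.

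By Theorem \ref{T: intro interpolation} and compactness, there is a unique $u\in A^*$ such that some curve with parameters $(u,z')$ agrees with $\gamma$ at both $x$ and $\xi(x,s)$. Denote it by $\Theta(p,z',s)$. So $\Theta$ is $\N$-definable. Let $G_{u,z'}$ be the curve through $(x,\gamma(x))$ with parameters $(u,z')$.

We claim that there is a box whose standard points $(p,z',s,s')$ all satisfy
\begin{equation}\label{E: rigid}
G_{u,z'}(v_{s'})\sim\gamma(v_{s'}),\quad\text{where }u=\Theta(p,z',s).
\end{equation}
Consider the definable condition on $(p,z')$ that $\gamma$ has the same germ at $x$ as $G_{u,z'}$, for some $u\in A^*$. If it holds on a box, then $\Theta$ is independent of $s$ at standard $(p,z')$, and the claim follows. So after shrinking, we may assume it never holds.

Suppose that $s$ absorbs $x$ in $\Theta$ at a standard point, and let $u$ be the value of $\Theta$ there. Keep $a,b,z,z'$ fixed. By compactness, for each standard $x'$ near $x$ there is $s'\in S$ such that $\Theta$ has the value $u$ at $(x',s')$. Let $R(x')$ be the $b$-coordinate of the curve through $(x',\gamma(x'))$ with parameters $(u,z')$. Then $R(x')=R(\xi(x',s'))$, and $\xi(x',s')\in\mu(x')-\{x'\}$. So $R$ is injective on no box near $x$. By Lemma \ref{L: injective}, $R$ is locally constant at some standard $x'$. At that point $\gamma$ has the germ of a curve with parameters $(u,z')$, contrary to our assumption.

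Thus Lemma \ref{L: absorb} applies. For all standard $(p,z',s,s')$ in some box, it gives $x'\in\mu(x)$ such that $\Theta$ has the same value $u$ at $(x,s)$ and at $(x',s')$. So some curve with parameters $(u,z')$ agrees with $\gamma$ on the vector $v'=(x',\xi(x',s'))$. By (G1), $G_{u,z'}(v')\sim\gamma(v')$. By (\ref{E: test}), $v'\sim v_{s'}$. Both curves preserve $\sim$, so (\ref{E: rigid}) follows. This proves the claim.

Fix standard $z'$ and $s$ from this box. Let $O'\subset O$ be a box, in the coordinates $(x,y,t,a,a',s')$, lying in the range of the remaining variables $(p,s')$. Let $(x,y,t)$ and $Q$ be as in the statement. Then (\ref{E: rigid}) is an external condition on $(a,a',s')$, which holds at all standard points of $Q$. By Lemma \ref{L: domination}, it holds on a box $A\times A'\times S'\subset Q$.

So for each $(a,a')\in A\times A'$ there is $u\in A^*$ with $G_{a,a'}(v_{s'})\sim G_{u,z'}(v_{s'})$ for all $s'\in S'$. The point $(x,\gamma(x),z')$ does not depend on $(a,a')$, and $A^*$ is good there. Rigidity now follows from (G2).
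\end{proof}

\section{Construction of the Field}

\subsection{Step 1: A Local Ring of Endomorphisms}

Start with a box of tuples $(x,y,t,t',a,a',a'',s)$ whose standard points are generic. Apply Proposition \ref{P: rigid} to $\Sigma$ in the variables $(x,y,t,a,a',s)$, and then to $\Pi$ in the variables $(x,y,t',a,a'',s)$. Fix standard $x,y,t,t'$ in the resulting box, and let $e,\alpha,\beta$ be as in \S 5.2. Shrinking repeatedly, we obtain boxes $A,A',A'',S$ with the following properties:
\begin{enumerate}
\item $\Sigma$ is rigid on $A\times A'\times S$, and $\Pi$ is rigid on $A\times A''\times S$.
\item $A$, $A'$ and $A''$ are good for $F$ at $(x,y)$, $(x,t)$ and $(y,t')$, respectively. The curves $F_a^{x,y}$, for $a\in A$, have distinct values at each point of $\mu(x)-\{x\}$.
\item For each of the vectors $v_s$, $F_a^{x,y}(v_s)$ and $\Pi_{a,a''}(v_s)$, the associated relation $\equiv$ does not depend on the parameters.
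\item The vectors $\alpha F_a^{x,y}(v_s)$, $\beta F_{a'}^{x,t}(v_s)$ and $\Sigma_{a,a'}(v_s)$ all have the same associated relation $\equiv$.
\end{enumerate}
Here (2) comes from Lemma \ref{L: good} and Theorem \ref{T: intro interpolation}. Conditions (3) and (4) hold at standard points of a small box by Corollary \ref{C: central}(2) and Lemma \ref{L: sum}, since tangent isomorphisms respect $\equiv$. They extend to a smaller box by Lemma \ref{L: domination}.

Fix standard $a_0\in A$, $a'_0\in A'$, $a''_0\in A''$ and $s_0\in S$. Put $\xi_0=\xi(x,s_0)$, $T=T(\xi_0)$ and $v=[\xi_0]\in T$. By Lemma \ref{L: derivative}, the curves $F_a^{x,y}$, $F_{a'}^{x,t}$ and $F_{a''}^{y,t'}$ induce isomorphisms of topological groups
$$h_a:T\to T_y,\qquad h'_{a'}:T\to T_t,\qquad h''_{a''}:T_y\to T_{t'}.$$
By (3) and (4), the targets do not depend on the parameters, and $\alpha$ and $\beta$ map $T_y$ and $T_t$ onto the same group.

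By Lemma \ref{L: functor}(2) and compactness, the sets $\{h_av:a\in A_1\}$, for boxes $A_1\subset A$ around $a_0$, form a neighborhood basis of $h_{a_0}v$. The same holds for $a'\mapsto h'_{a'}v$, for $a''\mapsto h''_{a''}h_{a_0}v$, and for $s\mapsto[\xi(x,s)]$. Similarly, $h''_{a''}h_av$ is as close as we like to $h''_{a''_0}h_{a_0}v$ when $(a,a'')$ lies in a small box around $(a_0,a''_0)$.

In particular, the subgroup $T_0$ generated by the $[\xi(x,s)]$, for $s\in S$, is open. Rigidity now reads as follows:
\begin{itemize}
\item[(R)] Two maps of the form $\alpha h_a+\beta h'_{a'}$ which agree at $v$ agree on $T_0$. The same holds for two maps of the form $h''_{a''}h_a$.
\end{itemize}

Put $\lambda_a=h_{a_0}^{-1}h_a$ and $r_a=\lambda_a-1$. These are continuous endomorphisms of $T$. Write $f\doteq g$ if $f$ and $g$ agree on an open subgroup containing $v$.

\begin{lemma}\label{L: ring}
\begin{enumerate}
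\item For $a,c\in A$, the following are equivalent: $r_a=r_c$; $r_av=r_cv$; $r_a$ and $r_c$ have the same germ at $0$. If $a$ is standard, they are also equivalent to $c\in\mu(a)$.
\item For each box $A_1\ni a_0$ there is a box $A_2\ni a_0$ such that, for $a,c\in A_2$, each of $r_a+r_c$, $r_a-r_c$ and $r_ar_c$ is $\doteq r_u$ for some $u\in A_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (G2), if $h_a$ and $h_c$ agree on one generator, then they are equal. The element $v$ is a generator, and by Lemma \ref{L: small} there are generators arbitrarily close to $0$. The last statement follows from Lemma \ref{L: functor}(2) and property (2) above.

(2) Let $a$ and $c$ be close to $a_0$. Choose $a'$ close to $a'_0$ such that
$$\alpha h_a+\beta h'_{a'_0}=\alpha h_{a_0}+\beta h'_{a'}$$
holds at $v$. Then choose $u$ close to $a_0$ such that
$$\alpha h_u+\beta h'_{a'_0}=\alpha h_c+\beta h'_{a'}$$
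holds at $v$. By (R), both identities hold on $T_0$. Subtracting them gives $r_u\doteq r_a+r_c$. If we choose $c'$ with $r_{c'}v=-r_cv$, this and (1) give $r_{c'}+r_c\doteq 0$. So differences are covered too.

For products, choose $a''$ close to $a''_0$, and then $u$ close to $a_0$, such that
$$h''_{a''}h_{a_0}=h''_{a''_0}h_a\quad\text{and}\quad h''_{a''}h_c=h''_{a''_0}h_u$$
hold at $v$. By (R), they hold on $T_0$. On $T_0\cap\lambda_c^{-1}T_0$ we get
$$h''_{a''_0}h_u=h''_{a''}h_{a_0}\lambda_c=h''_{a''_0}h_a\lambda_c.$$
This open subgroup contains $v$ when $c$ is close to $a_0$. So $\lambda_u\doteq\lambda_a\lambda_c$, that is, $r_ar_c\doteq r_u-r_a-r_c$. Now use the case of differences.
\end{proof}

\subsection{Step 2: No Zero Divisors}

Let $\mathcal R$ be the ring of germs at $0$ generated by $1$ and the $r_a$.

\begin{lemma}\label{L: domain}
$\mathcal R$ has no zero divisors.
\end{lemma}

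\begin{proof}
For boxes $S'\subset S$ around $s_0$, put $B(S')=\{[\xi(x,s)]-v:s\in S'\}$. These sets form a neighborhood basis of $0$. They are uniformly definable in $\N^{\Sh}$, inside a quotient of $\mu(x)$. Let $B=B(S)$. Let $f$ be a polynomial in the $r_a$ whose germ is non-zero. Then $f$ is a continuous endomorphism of $T$, and its restriction to $B+B$ is definable in $\N^{\Sh}$.

Suppose $\ker f\cap B$ is infinite, and fix $k$. Choose distinct $m_1,\dots,m_k\in\ker f\cap B$. Choose $S'$ so that the sets $m_i+B(S')$ are disjoint. Since $f$ is continuous and vanishes on no neighborhood of $0$, there are $n_1,\dots,n_k\in B(S')$ with distinct images under $f$. Then $m_i+n_j\in m_l+B(S')$ exactly when $l=i$, and $f(m_i+n_j)=f(n_l)$ exactly when $l=j$. This contradicts the dp-minimality of $\N^{\Sh}$.

So $f$ has trivial kernel near $0$. A composite of two such maps also has trivial kernel near $0$. Since $T$ is not discrete (Lemma \ref{L: small}), its germ is non-zero.
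\end{proof}

\subsection{Step 3: Fractions}

We use a theorem of Hempel and Palac\'in \cite{HP}: a definable division ring of burden $n$ has dimension at most $n$ over its center. In particular, one of dp-rank $1$ is commutative.

\begin{lemma}\label{L: fractions}
Let $R_0$ be a subset of a ring without zero divisors. Let $\mathcal F$ be a downward directed family of infinite subsets of $R_0$, and let $R_1\in\mathcal F$. Assume:
\begin{enumerate}
\item[(a)] For each $X\in\mathcal F$ there is $Y\in\mathcal F$ with $Y-Y\subset X$.
\item[(b)] For each $r\in R_1$ and $X\in\mathcal F$ there is $Y\in\mathcal F$ with $rY\subset X$.
\item[(c)] $(r,t,r',t')\mapsto rt+r't'$ maps $R_1^4$ into $R_0$.
\end{enumerate}
Suppose some structure interprets $R_0$, $R_1$ and the map in (c), with $R_0$ of dp-rank $1$. Then it interprets a field $K$ of dp-rank $1$ and an injection $R_1\to K$.
\end{lemma}

\begin{proof}
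Let $\mathcal R_1$ be the subring generated by $1$ and $R_1$. Using (a), property (b) extends to all $r\in\mathcal R_1$. So every non-zero element of $\mathcal R_1$ has a non-zero right multiple in $R_1$.

For non-zero $r,r'\in R_1$, the map $(t,t')\mapsto rt+r't'$ cannot be injective on $R_1^2$, by dp-rank. So $r$ and $r'$ have a common non-zero right multiple. Thus $\mathcal R_1$ is a right Ore domain. Let $K$ be its division ring of fractions. Taking a common denominator and using (b), we obtain:
\begin{itemize}
\item[($\dagger$)] For $k_1,\dots,k_n\in K$ there is a non-zero $d\in R_1$ with $k_id\in R_1$ for all $i$.
\end{itemize}
So every element of $K$ is $rs^{-1}$, with $r,s\in R_1$ and $s\neq 0$. By ($\dagger$), the equation $rs^{-1}+r's'^{-1}=r''s''^{-1}$ holds if and only if there are $t,t',t''\in R_1$ with
$$st=s't'=s''t''\neq0,\qquad rt+r't'=r''t''.$$
Likewise $rs^{-1}\cdot r's'^{-1}=r''s''^{-1}$ holds if and only if there are $t,t',t''\in R_1$ with
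$$s't'=s''t''\neq0,\qquad st=r't',\qquad rt=r''t''.$$
Equality of fractions is the case $r'=0$ of the first condition. So $K$ is interpretable. The inclusion of $R_1$ is definable, since $r=r's'^{-1}$ means $rs'=r'$.

By ($\dagger$), a right multiplication moves any finite ict-pattern from $K$ into $R_1$. So $K$ has dp-rank $1$, and is therefore a field.
\end{proof}

\subsection{Concluding}

\begin{definition}\label{D: compact}
A definable set is \textit{definably compact} if every definable downward directed family of non-empty relatively closed subsets has non-empty intersection. We call $\M$ \textit{definably locally compact} if each point has arbitrarily small definably compact neighborhoods.
\end{definition}

\begin{proof}[Proof of Theorem \ref{T: main}]
For a box $A_1\subset A$ around $a_0$, let $R(A_1)=\{r_a:a\in A_1\}\subset\mathcal R$. Let $\mathcal F$ be the family of these sets. By Lemma \ref{L: ring}, they are infinite, and (a)--(c) hold with $R_0=R(A)$ and $R_1=R(A_1)$ for small $A_1$. We check that the data is interpretable in $(\N,\mu(a_0))$.

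Put $\ell_a=(F_{a_0}^{x,y})^{-1}\circ F_a^{x,y}$, so that $\ell_a$ induces $\lambda_a$. Fix a loop structure on $\mu(x)$ as in \S 5.2. The coset $[\xi_0]$ equals $\{\ell_a(\xi_0):a\in\mu(a_0)\}$, so $\nu(\xi_0)$ is definable in $(\N,\mu(a_0))$. By Lemma \ref{L: ring}(1), $r_a=r_c$ exactly when $\ell_a(\xi_0)$ and $\ell_c(\xi_0)$ lie in the same coset. So $R_0$ is a definable quotient of $A$, and has dp-rank $1$.

For $\bar a=(a_1,\dots,a_4)$, the element $v+(r_{a_1}r_{a_2}+r_{a_3}r_{a_4})v$ of $T$ is represented by a term $\tau(\bar a,\xi_0)$ in the loop operations and the maps $\ell_{a_i}$. If $\bar a\in\mu(a_0)^4$, then $\tau(\bar a,\xi_0)\in[\xi_0]$. By compactness, if $A_1$ is small then for each $\bar a\in A_1^4$ there is a unique $u\in A$ with $\ell_u(\xi_0)=\tau(\bar a,\xi_0)$. Write $u=\Lambda(\bar a,\xi_0)$, where $\Lambda$ is an $\M$-definable partial function. By Lemma \ref{L: ring},
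$$r_u=r_{a_1}r_{a_2}+r_{a_3}r_{a_4}\quad\text{in }\mathcal R.$$
So the map in (c) is definable. Lemmas \ref{L: domain} and \ref{L: fractions} give the field $K$. Let $\pi(a)=r_a$ for $a\in A_1$. This is injective on standard points by Lemma \ref{L: ring}(1), which proves (1)--(3) for the neighborhood $A_1$.

Now suppose $\M$ is definably locally compact. Let $D\subset A$ be an arbitrarily small definably compact neighborhood of $a_0$. Shrink $A_1$ so that $\Lambda(\bar a,\xi_0)\in D$ for all $\bar a\in A_1^4$. Apply Lemma \ref{L: germs} to the formula $\Lambda(\bar a,\xi)\in B$ in the variable $\xi$, where $B$ ranges over basic open sets. We get a definable set $Y\ni\xi_0$ such that every point of $Y\cap\mu(x)$ satisfies the same standard instances as $\xi_0$.

Fix a standard $\bar a\in A_1^4$. The closures in $D$ of the sets $D\cap\Lambda(\bar a,Y\cap V)$, for boxes $V\ni x$, form a definable directed family of non-empty sets. Let $c\in D(M)$ lie in all of them. For each box $B\ni c$, some $\xi\in Y\cap\mu(x)$ satisfies $\Lambda(\bar a,\xi)\in B$, and hence so does $\xi_0$. Thus $\Lambda(\bar a,\xi_0)\in\mu(c)$, and
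$$r_c=r_{a_1}r_{a_2}+r_{a_3}r_{a_4}.$$
Moreover $c$ is the limit of $\Lambda(\bar a,\xi)$ as $\xi$ tends to $x$ within $Y$. So $c$ is an $\M$-definable function of $\bar a$. The same argument applies to $r_{a_1}-r_{a_2}$.

Since $D$ can be taken arbitrarily small, the sets $\{r_a:a\in A_1(M)\}$ satisfy (a)--(c). They are interpreted in $\M$ by $A_1(M)$ itself. Lemma \ref{L: fractions}, applied in $\M$, gives the last statement of the theorem.
\end{proof}

Finally, we combine this with \cite{CH}. As there, $\M$ is \textit{non-trivial} if over some parameter set there is a triple of dimension $2$, each entry of which is algebraic over the other two.

\begin{corollary}\label{C: trichotomy}
Let $\M$ be a sufficiently saturated, separable, dp-minimal, t-minimal structure with the independent neighborhood property. Exactly one of the following holds:
\begin{enumerate}
\item $\M$ is trivial.
\item $\M$ is non-trivial and topologically 1-based. In this case, some open subset of $M$ is a type-definable, locally linear, abelian topological group.
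\item $\M$ is not topologically 1-based. In this case, some non-empty open subset of $M$ embeds in an infinite field interpretable in the Shelah expansion of an elementary extension. If $\M$ is definably locally compact, the field and the embedding can be found in $\M^{eq}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Case (2) is \cite[Theorem 1]{CH}, and case (3) is Theorem \ref{T: main}. In case (3), the triple $(y,t,W(y,t))$, for generic $(y,t)$, shows that $\M$ is non-trivial. So the cases are exclusive.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHHJP} J. P. Acosta, Y. Halevi, A. Hasson, W. Johnson and Y. Peterzil, \textit{On differentiability in weakly o-minimal expansions of fields}, arXiv:2610.03628.

\bibitem{Br} R. H. Bruck, \textit{A Survey of Binary Systems}, Springer, 1958.

\bibitem{CH} B. Castle and A. Hasson, \textit{Topologically 1-based t-minimal structures}, with an appendix by W. Johnson, arXiv:2508.18558.

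\bibitem{CHY} B. Castle, A. Hasson and J. Ye, \textit{Zilber's trichotomy in Hausdorff geometric structures}, arXiv:2405.02209.

\bibitem{CS} A. Chernikov and P. Simon, \textit{Externally definable sets and dependent pairs}, Israel J. Math. 194 (2013).

\bibitem{CHR} R. Cluckers, I. Halupczok and S. Rideau-Kikuchi, \textit{Hensel minimality I}, Forum Math. Pi 10 (2022).

\bibitem{DM} F. Delon and F. Maalouf, \textit{Group construction in non-trivial geometric C-minimal structures}, arXiv:1410.4045.

\bibitem{DG} A. Dolich and J. Goodrick, \textit{Tame topology over definable uniform structures}, arXiv:1505.06455.

\bibitem{HP} N. Hempel and D. Palac\'in, \textit{Division rings with ranks}, Proc. Amer. Math. Soc. 146 (2018).

\bibitem{HPP} E. Hrushovski, Y. Peterzil and A. Pillay, \textit{Groups, measures, and the NIP}, J. Amer. Math. Soc. 21 (2008).

\bibitem{HZ} E. Hrushovski and B. Zilber, \textit{Zariski geometries}, J. Amer. Math. Soc. 9 (1996).

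\bibitem{Jdp} W. Johnson, \textit{On dp-minimal fields}, arXiv:1507.02745.

\bibitem{Jdpf} W. Johnson, \textit{Dp-finite fields I: infinitesimals and positive characteristic}, arXiv:1903.11322.

\bibitem{Jvis} W. Johnson, \textit{Visceral theories without assumptions}, arXiv:2404.11453.

\bibitem{Jwom} W. Johnson, \textit{Weakly o-minimal fields have the exchange property but not generic differentiability}, arXiv:2606.08527.

\bibitem{KOU} I. Kaplan, A. Onshuus and A. Usvyatsov, \textit{Additivity of the dp-rank}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{PS} Y. Peterzil and S. Starchenko, \textit{A trichotomy theorem for o-minimal structures}, Proc. London Math. Soc. 77 (1998).

\bibitem{Sh} S. Shelah, \textit{Dependent first order theories, continued}, Israel J. Math. 173 (2009).

\bibitem{Si} P. Simon, \textit{On dp-minimal ordered structures}, J. Symbolic Logic 76 (2011).

\bibitem{SW} P. Simon and E. Walsberg, \textit{Tame topology over dp-minimal structures}, Notre Dame J. Form. Log. 60 (2019).

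\bibitem{W} E. Walsberg, \textit{Trace definability II: model-theoretic linearity}, arXiv:2605.12323.

\end{thebibliography}

\end{document}
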